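\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Main Theorem}
\newtheorem*{main*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\len}{\operatorname{length}}

\title[Nondense orbits and Katok's conjecture]
{Nondense Forward Orbits and Katok's Intermediate Entropy Conjecture for Partially Hyperbolic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Intermediate entropies, Nondense orbits, Dimension drop, Partially hyperbolic diffeomorphisms, Accessibility}

\begin{document}

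\begin{abstract}
Let $f:M\to M$ be a $C^2$ accessible, volume preserving, partially hyperbolic diffeomorphism with one dimensional center. We prove Katok's conjecture for $f$: every number in $[0,\htop(f))$ is the entropy of an ergodic measure. We also prove that the topological entropy is continuous at $f$ in the $C^1$ topology. Nothing is assumed about the integrability of the center bundle, the center exponent, or the minimality of the strong foliations. Both results come from an estimate on nondense orbits which holds in every center dimension: the points whose forward orbit misses a nonempty open set form a set of dimension less than $\dim M$. On the other hand, we show that Katok's conjecture is false for general partially hyperbolic diffeomorphisms, even with one dimensional unstable manifolds. We give a $C^\infty$ counterexample with two dimensional center, and a volume preserving one with four dimensional center.
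\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nondense orbits}
For a diffeomorphism $f$ of a compact manifold $M$ and a point $y\in M$, let
\[
E(f,y):=\{z\in M: y\notin\overline{\{f^k(z),\,k\ge 0\}}\}.
\]
In the presence of hyperbolicity this set tends to have full Hausdorff dimension, even when it has zero volume. Urba\'nski \cite{U} proved results of this kind for expanding maps and transitive Anosov diffeomorphisms, and Kleinbock and Margulis \cite{KM} for homogeneous flows. Using Schmidt games on unstable manifolds, Wu treated partially hyperbolic diffeomorphisms, first under a conformality assumption and then in general.

\begin{theorem}\label{wu}
(cf. \cite{Wu1}, \cite{Wu2}) If $f$ is a $C^{1+\alpha}$ partially hyperbolic diffeomorphism, then $\dim_H(E(f,y)\cap V)=\dim M$ for all $y\in M$ and all nonempty open $V\subset M$.
\end{theorem}

The complementary question is whether the dimension drops when the point $y$ is replaced by an open set. For homogeneous flows see \cite{EKP}, \cite{KMi}. The method of \cite{KMi} needs exponential mixing, which is not available for general partially hyperbolic systems.

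\subsection{Intermediate entropies}
One purpose of studying nondense orbits in \cite{Wu1} was to produce invariant measures, with a view to the following problem.

\begin{conjecture}[Katok]\label{katok}
A $C^2$ diffeomorphism $f$ of a compact manifold has an ergodic measure of entropy $\beta$ for each $\beta\in[0,\htop(f))$.
\end{conjecture}

On surfaces this follows from Katok's horseshoe theorem \cite{Ka}. It is known for certain skew products \cite{Sun1}, for toral automorphisms \cite{QS}, and for certain homogeneous systems \cite{GSW}. Lin and Tian have recently disproved it in general.

\begin{theorem}
(cf. \cite{LT}) In every dimension at least three there are smooth diffeomorphisms for which Conjecture \ref{katok} fails.
\end{theorem}

The partially hyperbolic case was singled out in \cite{Wu1}, with the hope that at least most intermediate entropies occur when the unstable manifolds are one dimensional or $f$ is conformal on them. The obstacle is a measure of large entropy with a zero center exponent. For one dimensional center it has been overcome under additional hypotheses: a hyperbolic measure of maximal entropy \cite{Ur}, or minimal strong foliations together with blenders \cite{DGS}, \cite{YZ}. The same obstacle appears in a second problem.

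\begin{conjecture}[cf. \cite{SY}, \cite{HSX}]\label{cont}
Topological entropy is continuous on the space of partially hyperbolic diffeomorphisms with one dimensional center.
\end{conjecture}

Our two main theorems are the following. Section 2 contains the complete statements.

\begin{main*}
Every $C^2$ accessible, volume preserving, partially hyperbolic diffeomorphism with one dimensional center satisfies Conjecture \ref{katok}, and is a continuity point of the topological entropy.
\end{main*}

\begin{main*}
Conjecture \ref{katok} fails for $C^\infty$ partially hyperbolic diffeomorphisms with one dimensional unstable manifolds. A counterexample can be chosen with two dimensional center, or volume preserving with four dimensional center.
\end{main*}

\subsection{From nondense orbits to invariant measures}
To prove the first theorem we concatenate long orbit segments which are typical for a given measure. We cut the segments so that they can be followed from every unstable disk through a fixed ball $V$. The problem is to get back to $V$ quickly after each segment, since we may land on an unstable leaf which never returns.

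This is where nondense orbits enter. We show that the volume of the set of points avoiding $V$ up to time $N$ decays exponentially in $N$. It follows that an unstable disk which does not return soon contains an orbit along which the center expands. After enough expansion we may move in the center direction without disturbing the past, and then a return is always possible. The typical segments contract the center very little, so the total time spent on expansion is negligible.

We borrow several ideas. The combination of accessibility with invariance of volume in both time directions goes back to Brin \cite{Br}, and J. Yang \cite{Ya} used it to obtain center expansion for Gibbs $u$-states. The times at which we move along the center are hyperbolic times in the sense of \cite{ABV}. The Baire argument giving exact entropy values follows Sun \cite{Sun2}. In the counterexample, the entropy gap comes from isolating a subshift, as in \cite{LT}, and from running an Anosov flow at a speed that depends on a center coordinate, as in an example of \cite{HSX}.

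\section{Formulation of results}
Throughout, $M$ is a closed connected Riemannian manifold of dimension $n$. We call a diffeomorphism $f$ of $M$ \emph{partially hyperbolic} if it has a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ nontrivial, such that for a suitable metric
\[
\|T_xfv^s\|<\|T_xfv^c\|<\|T_xfv^u\|,\qquad \|T_xfv^s\|<1<\|T_xfv^u\|
\]
for all $x\in M$ and all unit vectors $v^\sigma\in E^\sigma_x$. The bundles $E^s$ and $E^u$ are tangent to invariant foliations $W^s$ and $W^u$. We say that $f$ is \emph{accessible} if any two points are joined by a path made of finitely many arcs in leaves of these foliations. It is \emph{volume preserving} if it preserves a probability measure $m$ with smooth positive density.

\begin{main}\label{main1}
Let $f$ be a $C^2$ accessible, volume preserving, partially hyperbolic diffeomorphism with $\dim E^c=1$. Then:
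\begin{enumerate}
\item for each ergodic measure $\mu$ and each $\beta\in[0,h_\mu(f))$, the measure $\mu$ is a weak$^*$ limit of ergodic measures of entropy exactly $\beta$; in particular Conjecture \ref{katok} holds for $f$;
\item the function $\htop:\mathrm{Diff}^1(M)\to\mathbb R$ is continuous at $f$.
\end{enumerate}
\end{main}

The perturbations in (2) need not preserve volume. Known results on accessibility give:

\begin{corollary}\label{generic}
Both conclusions of Main Theorem \ref{main1} hold
\begin{enumerate}
\item on a $C^1$ open and $C^r$ dense subset of the $C^r$ volume preserving partially hyperbolic diffeomorphisms with $\dim E^c=1$, for every $r\ge2$;
\item for all $C^2$ volume preserving partially hyperbolic diffeomorphisms of a closed $3$-manifold whose fundamental group is not virtually solvable.
\end{enumerate}
\end{corollary}

\begin{main}\label{main2}
For every $h_*>2$ there is a $C^\infty$ volume preserving partially hyperbolic diffeomorphism $f$ of a closed $6$-manifold, with $\dim E^s=\dim E^u=1$, such that $\htop(f)=h_*$ and
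\begin{equation}\label{e:gap}
\{h_\nu(f):\nu\text{ ergodic}\}\subset[0,2]\cup\{h_*\}.
\end{equation}
The restriction of $f$ to an invariant closed $4$-manifold is partially hyperbolic with $\dim E^c=2$, and also has topological entropy $h_*$.
\end{main}

So the entropies that occur can form an arbitrarily small proportion of $[0,\htop(f)]$. The tool behind Main Theorem \ref{main1} is the following counterpart of Theorem \ref{wu}. For $U\subset M$ put
\[
K_N(U):=\{z\in M: f^j(z)\notin U\text{ for }0\le j<N\},\qquad K(U):=\bigcap_{N\ge1}K_N(U).
\]

\begin{theorem}\label{drop}
Let $f$ be a $C^2$ accessible, volume preserving, partially hyperbolic diffeomorphism, with center of any dimension. For each nonempty open set $U$ there are $C,\kappa>0$ such that $m(K_N(U))\le Ce^{-\kappa N}$ for all $N$. Moreover, the upper box dimension of $K(U)$ is less than $n$.
\end{theorem}

In particular every proper compact invariant set has Hausdorff dimension less than $n$. No center bunching is required.

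\begin{remark}
The examples in Main Theorem \ref{main2} are not claimed to be accessible. We do not settle Conjecture \ref{katok} for accessible volume preserving systems with $\dim E^c\ge2$. Nor do we settle Conjectures \ref{katok} and \ref{cont} for all systems with $\dim E^c=1$. Accessibility and invariance of volume are used in Main Theorem \ref{main1} only through Corollary \ref{hitting}.
\end{remark}

Theorem \ref{drop} is proved in Section 3. Section 4 contains the strategy for concatenating orbit segments. Main Theorem \ref{main1} and Corollary \ref{generic} are proved in Section 5, and Main Theorem \ref{main2} in Section 6, which is independent of the others.

We write $B(x,r)$ for a ball in $M$, and $B^s(x,r)$, $B^u(x,r)$ for balls in the leaves through $x$ with their induced metrics. We put
\[
S_lh:=\sum_{j=0}^{l-1}h\circ f^j,\qquad d_l(x,y):=\max_{0\le j<l}d(f^jx,f^jy),
\]
and denote by $B_l(x,r)$ the closed ball for $d_l$, with $B_0(x,r)=M$. An index $g$ means that $f$ is replaced by $g$.

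\section{Dimension drop}
In this section $f$ is as in Theorem \ref{drop}. Fix $\lambda<1$ such that $f$ contracts stable leaves, and $f^{-1}$ contracts unstable leaves, by the factor $\lambda$.

The foliations $W^\sigma$, $\sigma=s,u$, are absolutely continuous with bounded Jacobians (cf. \cite{BW}). Hence $M$ is covered by open foliation boxes for $W^\sigma$ with the following properties: the plaques $P$ have intrinsic diameter at most $1$, and the conditional probabilities $m_P$ of $m$ have densities with respect to leaf volume which are bounded away from $0$ and $\infty$, uniformly in $P$. We call these \emph{$\sigma$-boxes}.

\begin{definition}
A Lipschitz function $h:M\to\mathbb R$ is \emph{$\sigma$-negative} if it has compact support in a $\sigma$-box and $\int h\,dm_P\le0$ for almost every plaque $P$ of this box.
\end{definition}

\begin{lemma}\label{deviation}
If $h$ is $s$-negative or $u$-negative and $\epsilon>0$, there is $\kappa>0$ such that $m\{S_Nh\ge\epsilon N\}\le e^{-\kappa N}$ for all $N\ge1$.
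\end{lemma}

\begin{proof}
Since $m$ is invariant, the Birkhoff sums of $h$ for $f$ and for $f^{-1}$ have the same distribution. So we may assume that $h$ is $u$-negative. After rescaling, $|h|\le1$ and $h$ is $1$-Lipschitz. For $0<t\le1$ let
\[
Z_N:=\int e^{tS_Nh}\,dm,\qquad \Psi:=\exp\Big(t\sum_{j=1}^Nh\circ f^{-j}\Big).
\]
Then $Z_N=\int\Psi\,dm$ and $Z_{N+1}=\int e^{th}\Psi\,dm$. On a plaque $P$ the oscillation of $\log\Psi$ is at most $Lt$, where $L=\lambda/(1-\lambda)$. Since $\int h\,dm_P\le0$,
\[
\int h\Psi\,dm_P\le\int h\,(\Psi-\inf_P\Psi)\,dm_P\le(e^{Lt}-1)\int\Psi\,dm_P.
\]
Integrating over the plaques and using $e^{th}\le1+th+t^2$, we get
\[
Z_{N+1}\le\big(1+t(e^{Lt}-1)+t^2\big)Z_N\le e^{Ct^2}Z_N,
\]
where $C$ depends only on $\lambda$. Thus $m\{S_Nh\ge\epsilon N\}\le e^{(Ct^2-\epsilon t)N}$, and we take $t$ small.
\end{proof}

\begin{lemma}\label{barrier}
For each nonempty open set $U$ there is a finite sum $G$ of $s$-negative and $u$-negative functions such that $G\ge1$ on $M\setminus U$.
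\end{lemma}

\begin{proof}
Let $A$ be the set of points $y$ for which there are such a finite sum $G_y$ and a neighborhood $O_y$ of $y$ with
\[
G_y\ge0\text{ on }M\setminus U,\qquad G_y\ge1\text{ on }O_y\setminus U.
\]
Taking $G_y=0$ shows that $U\subset A$.

Suppose that $y\in A$ and that $x,y$ lie in the same plaque of a $\sigma$-box $\Pi$. Choose a Lipschitz function $0\le b_y\le1$ with compact support in $O_y\cap\Pi$ and equal to $1$ near $y$. By continuity of the foliation and the lower bound on the densities, there are $a>0$ and a neighborhood $O\subset\Pi$ of $x$ such that $\int b_y\,dm_P\ge a$ for the plaques $P$ meeting $O$. Choose a Lipschitz function $0\le b_x\le1$ with compact support in $O$ and equal to $1$ near $x$. Then $b_x-b_y/a$ is $\sigma$-negative, and
\[
G_x:=b_x-b_y/a+G_y/a\ge b_x\quad\text{on }M\setminus U.
\]
So $x\in A$. Hence $A$ is saturated by both foliations, and $A=M$ by accessibility. Finitely many of the $O_y$ cover $M$, and we add the corresponding $G_y$.
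\end{proof}

\begin{proof}[Proof of Theorem \ref{drop}]
Write $G=h_1+\dots+h_q$ as in Lemma \ref{barrier}. On $K_N(U)$ we have $S_NG\ge N$, so $S_Nh_i\ge N/q$ for some $i$. Lemma \ref{deviation} gives the first assertion.

Now take a ball $B(y,2r)\subset U$, let $\kappa$ be the exponent for $B(y,r)$, and let $L>1$ be a Lipschitz constant for $f$. The $rL^{-N}$-neighborhood of $K(U)$ lies in $K_N(B(y,r))$, so its volume is $O(e^{-\kappa N})$. Hence the upper box dimension of $K(U)$ is at most $n-\kappa/\log L$.
\end{proof}

\begin{corollary}\label{hitting}
For each $r>0$ there is $C(r)$ such that for all $x,y\in M$ and $0<t\le1/2$ one can find $w\in B(x,t)$ and $1\le j\le C(r)\log(1/t)$ with $f^j(w)\in B(y,r)$. The same holds for $f^{-1}$.
\end{corollary}

\begin{proof}
There is a finite family of nonempty open sets $U$ such that every ball of radius $r$ contains one of them. The volume of $B(x,t)$ is at least a constant times $t^n$. This exceeds $m(f^{-1}K_N(U))$ once $N$ is a large enough multiple of $\log(1/t)$.
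\end{proof}

\section{Concatenating orbit segments along unstable manifolds}

\subsection{Center curves}
In Sections 4 and 5, $f$ is as in Main Theorem \ref{main1}. The bundle $E^c$ is H\"older continuous, so the function
\[
\varphi(x):=\log\|T_xf|_{E^c_x}\|
\]
satisfies $|\varphi(x)-\varphi(y)|\le C_\varphi d(x,y)^\theta$ for some $C_\varphi,\theta>0$.

Below, ``$g$ close to $f$'' refers to the $C^1$ topology and includes $g=f$. Such a $g$ is partially hyperbolic, and its bundles and its local stable and unstable leaves converge uniformly to those of $f$ as $g\to f$ (cf. \cite{HPS}). We increase $\lambda<1$ so that it serves for all $g$ close to $f$, and let $L_0\ge1$ be a common Lipschitz constant for the maps $g^{-1}$. The function $\varphi$ will always be the one defined by $f$.

A \emph{center curve} of $g$ is a $C^1$ immersed curve tangent to $E^c_g$. By Peano's theorem, every point lies on a center curve which is infinitely long in both directions. We shall not need uniqueness.

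\begin{lemma}\label{transversal}
There are $r_0,c\in(0,1/2)$ such that the following holds for $g$ close to $f$. If $I$ is a center curve of $g$ of length $r\le r_0$, and $x$ is within distance $cr$ of its midpoint, then
\[
B^u_g(x,r)\cap B^s_g(x',r)\ne\emptyset\quad\text{for some }x'\in I.
\]
The same is true with $s$ and $u$ exchanged.
\end{lemma}

\begin{proof}
Use the exponential chart at the midpoint $p$, and parametrize $I$ by arclength as $\gamma(t)$, $|t|\le r/2$. Write the local leaves as graphs over $E^s_p$ and $E^u_p$. For $|v^s|,|v^u|\le r/2$ this gives points of $B^s_g(\gamma(t),r)$ and $B^u_g(x,r)$ of the form
\[
te+v^s+\text{error},\qquad x+v^u+\text{error},
\]
where $e$ is a unit vector in $E^c_p$. These points depend continuously on $(v^s,t,v^u)$. By continuity of the bundles, the errors are an arbitrarily small multiple of $r$ if $r_0$ is small and $g$ is close to $f$. For small $c$, the difference of the two points is therefore a small perturbation of the isomorphism $(v^s,t,v^u)\mapsto v^s+te-v^u$ on a box of size $r/2$. It has a zero by Brouwer's theorem.
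\end{proof}

\subsection{Two ways of returning}
The next lemma is the main application of Section 3.

\begin{lemma}[Return or expand]\label{dichotomy}
Given $\rho,r>0$, there is $T\ge1$ such that the following holds for $g$ close to $f$. For every ball $V$ of radius $r$ and every $x\in M$, there are $z\in B^u_g(x,2\rho)$ and $1\le j\le T$ with
\[
g^j(z)\in V\qquad\text{or}\qquad S^g_j\varphi(z)\ge3.
\]
\end{lemma}

\begin{proof}
Let $V=B(y,r)$. By uniform convergence of the local unstable leaves, it is enough to treat $g=f$ with the stronger conclusion that $z\in B^u(x,\rho)$, and that $f^j(z)\in B(y,r/2)$ or $S_j\varphi(z)\ge4$.

Let $C=C(r/8)$ be given by Corollary \ref{hitting}. Choose $0<r_1<r/8$ with $C_\varphi(2r_1)^\theta\le1/(4C)$, and then
\[
0<t<\min\{\rho,r_0,r_1,c\}\quad\text{with}\quad r_1t^{-1/2}\ge e^4.
\]
Since $ct\ge t^2$, there are $w\in B(x,ct)$ and $1\le j\le T:=2C\log(1/t)$ with $f^j(w)\in B(y,r/8)$. By Lemma \ref{transversal} there are a center curve $I$ of length at most $t$ from $w$ to a point $w'$, and a point $z\in B^u(x,t)\cap B^s(w',t)$.

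If $\len(f^iI)\le r_1$ for all $i\le j$, then $d(f^jz,y)\le t+r_1+r/8<r/2$. Otherwise let $i\in[1,j]$ be the first index with $\len(f^iI)>r_1$. For $l<i$ the curve $f^lI$ lies within $2r_1$ of $f^lz$. Therefore
\[
r_1<\len(f^iI)\le t\exp\Big(S_i\varphi(z)+\frac{i}{4C}\Big)\le t^{1/2}e^{S_i\varphi(z)},
\]
and $S_i\varphi(z)\ge4$.
\end{proof}

If we are also allowed to move along the center, we can always return.

\begin{lemma}\label{centerreturn}
Given $\delta,r>0$, there is $T'\ge1$ such that the following holds for $g$ close to $f$. For every ball $V$ of radius $r$ and every $x\in M$, there are a center curve of $g$ of length at most $\delta$ from $x$ to a point $x'$, a point $z\in B^u_g(x',\delta)$, and $1\le j\le T'$ with $g^j(z)\in V$.
\end{lemma}

\begin{proof}
Let $V=B(y,r)$. We may assume $\delta<\min\{r_0,r/4\}$. Corollary \ref{hitting} gives $T'$, a point $w\in B(x,c\delta)$ and $1\le j\le T'$ with $f^j(w)\in B(y,r/4)$. For $g$ close to $f$ we have $g^j(w)\in B(y,r/2)$. Lemma \ref{transversal}, with $s$ and $u$ exchanged, gives $x'$ and $z\in B^s_g(w,\delta)\cap B^u_g(x',\delta)$. Finally $d(g^jz,g^jw)\le\delta$.
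\end{proof}

\subsection{The strategy}
Put $A:=4+2/(1-\lambda)$, and choose $0<\rho_0<r_0$ with
\begin{equation}\label{e:rho0}
C_\varphi\sum_{j\ge0}(2\rho_0\lambda^j)^\theta\le1.
\end{equation}

\begin{proposition}\label{gluing}
Given $0<r\le\rho\le\rho_0$ and $0<\eta<1$, there are $\chi>0$ and $N_0$ with the following property. Let $N\ge N_0$, let $V$ be a ball of radius $r$, and let $\Lambda\subset M$ be finite. Assume that for all $x\in V$ and $w\in\Lambda$ there is $z\in B^u(x,\rho)$ with
\begin{equation}\label{e:word}
d_N(z,w)\le2\rho,\qquad \sum_{j=i}^{N-1}\varphi(f^jz)\ge-\chi N\quad(0\le i<N).
\end{equation}
Then for $g$ close to $f$ and every finite sequence $w_0,\dots,w_{k-1}$ in $\Lambda$, there are $z\in M$ and integers $0=\tau_0<\dots<\tau_{k-1}$ such that $\tau_{i+1}\ge\tau_i+N$,
\begin{equation}\label{e:shadow}
\tau_i\le(1+\eta)iN,\qquad\text{and}\qquad d(g^{\tau_i+j}z,f^jw_i)\le A\rho\quad(0\le j<N).
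\end{equation}
The neighborhood of $f$ does not depend on the sequence.
\end{proposition}

\begin{proof}
Let $T$ be given by Lemma \ref{dichotomy} and put $\chi:=\eta/(3T)$. Choose $\delta>0$ with
\begin{equation}\label{e:delta}
\sum_{j\ge0}\delta e^{-\chi j/2}\le\rho,\qquad
C_\varphi\sum_{j\ge0}(\delta e^{-\chi j/2})^\theta\le1,\qquad
C_\varphi(L_0\delta)^\theta\le\frac\chi4.
\end{equation}
Let $T'\ge T$ be given by Lemma \ref{centerreturn}. None of these constants depends on $N$. We take $g$ so close to $f$ that both lemmas apply and
\begin{equation}\label{e:close}
\big|\log\|T_xg|_{E^c_g}\|-\varphi(x)\big|\le\chi/4\quad\text{for all }x\in M.
\end{equation}

A \emph{position} is a pair $(z,\tau)$, where $z\in M$ and $\tau\ge0$ is an integer. Its \emph{endpoint} is $g^\tau(z)$, and its \emph{debt} is
\[
D(z,\tau):=\max_{0\le i\le\tau}\ \sum_{j=i}^{\tau-1}\big(\chi-\varphi(g^jz)\big)\ \ge0.
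\]
From the definition,
\begin{equation}\label{e:debt}
\begin{aligned}
D(z,\tau+l)&=\max\big\{D(z,\tau)+\chi l-S^g_l\varphi(g^\tau z),\ D(g^\tau z,l)\big\}\\
&\le D(z,\tau)+D(g^\tau z,l).
\end{aligned}
\end{equation}
By \eqref{e:word}, we may take $g$ closer to $f$, depending on $N$, so that for all $x\in V$ and $w\in\Lambda$ there is $x'\in B^u_g(x,2\rho)$ with
\begin{equation}\label{e:wordg}
d(g^jx',f^jw)\le3\rho\quad(0\le j<N),\qquad D(x',N)\le2\chi N+1.
\end{equation}

We use two kinds of jumps. Each changes $z$ and keeps $\tau$.

An \emph{unstable jump} moves the endpoint to a point of $B^u_g(g^\tau z,2\rho)$. It displaces $g^{\tau-l}(z)$ by at most $2\rho\lambda^l$. By \eqref{e:rho0} it increases the debt by at most $1$.

A \emph{center jump} is allowed only when $D(z,\tau)=0$. It moves the endpoint along a center curve $I$ of $g$ of length at most $\delta$. We claim that
\begin{equation}\label{e:pullback}
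\len(g^{-l}I)\le\delta e^{-\chi l/2}\qquad(0\le l\le\tau).
\end{equation}
Suppose this holds for the indices less than $l$. Then $g^{-1}I,\dots,g^{-l}I$ have length at most $L_0\delta$. By \eqref{e:delta}, \eqref{e:close} and $D(z,\tau)=0$, every $p\in I$ satisfies
\[
\log\|T_pg^{-l}|_{E^c_g}\|\le-\sum_{j=\tau-l}^{\tau-1}\varphi(g^jz)+\frac{\chi l}{2}\le-\frac{\chi l}{2}.
\]
This proves \eqref{e:pullback}. By \eqref{e:delta}, a center jump also increases the debt by at most $1$.

We start from $(z,0)$ with any $z\in V$, and play $k$ rounds. Round $i$ begins at a time $\tau_i$ with the endpoint in $V$. We first make an unstable jump to the point given by \eqref{e:wordg} for $w=w_i$, and advance the time by $N$. By \eqref{e:debt} this adds at most $2\chi N+2$ to the debt. Then we repeat the following step until the round ends.
\begin{enumerate}
\item[(a)] If the debt is zero, make the center jump and the unstable jump given by Lemma \ref{centerreturn}, and advance into $V$. The round ends.
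\item[(b)] If the debt is positive and the first alternative of Lemma \ref{dichotomy} holds at the endpoint, make the corresponding unstable jump and advance into $V$. The round ends.
\item[(c)] Otherwise make an unstable jump to a point $x'$ given by the second alternative. Advance by an integer $l\in[0,T]$ which maximizes $S^g_l\varphi(x')-\chi l$.
\end{enumerate}

In case (c) the maximum is at least $3-\chi T\ge2$, so $l\ge1$. Maximality also gives $D(x',l)=0$. By \eqref{e:debt}, such a step turns a debt $D$ into a debt of at most $\max\{D-1,0\}$. Hence every round ends, and all steps of type (c) in a round, except possibly the last one, reduce the debt by at least $1$.

A step of type (a) or (b) takes time at most $T'$ and adds at most $B:=2+T'(1+\|\varphi\|_\infty)$ to the debt. The debt starts at zero and is never negative. So the first $i$ rounds contain at most $i(2\chi N+B+3)$ steps of type (c), and
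\[
\tau_i\le i\big(N+T(2\chi N+B+3)+T'\big).
\]
As $2\chi T=2\eta/3$, this is at most $(1+\eta)iN$ if $N\ge N_0:=3(T(B+3)+T')/\eta$.

Finally, at each time there is at most one jump of each kind. So the jumps made after the segment of $w_i$ has been followed displace each point of that segment by at most $2\rho/(1-\lambda)+\rho$ in total. Together with \eqref{e:wordg}, this gives \eqref{e:shadow} for the final point $z$.
\end{proof}

\section{Measures of intermediate entropies}

\subsection{Known results on entropy}
We shall use three results from the literature.

\begin{proposition}\label{local}
(cf. \cite{BK}, \cite{Ka}) Let $\nu$ be an ergodic measure of $f$.
\begin{enumerate}
\item For $\nu$-almost every $x$, the upper and the lower limits of $-\frac1l\log\nu(B_l(x,a))$ as $l\to\infty$ both increase to $h_\nu(f)$ as $a\downarrow0$.
\item Let $R_l(a)$ be the least number of balls $B_l(\cdot,a)$ whose union has measure greater than $1/2$. Then $\limsup_l\frac1l\log R_l(a)$ increases to $h_\nu(f)$ as $a\downarrow0$.
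\end{enumerate}
\end{proposition}

\begin{proposition}\label{expansive}
(cf. \cite{Bo}, \cite{LVY}) A partially hyperbolic diffeomorphism $f$ with $\dim E^c=1$ is entropy expansive. Thus there is $\rho_1>0$ such that for all $a,\epsilon>0$, every set of $d_l$-diameter at most $\rho_1$ is covered by $C(a,\epsilon)e^{\epsilon l}$ balls $B_l(\cdot,a)$. The map $\nu\mapsto h_\nu(f)$ is upper semicontinuous, and $\htop$ is upper semicontinuous at $f$ in the $C^1$ topology.
\end{proposition}

\begin{proposition}\label{horseshoe}
(cf. \cite{Ka}, \cite{Ge}, \cite{ACW}) Let $\nu$ be an ergodic measure of a $C^2$ diffeomorphism with no zero Lyapunov exponent, and let $0<b<h_\nu(f)$. For each weak$^*$ neighborhood of $\nu$ there is a horseshoe of entropy greater than $b$ all of whose invariant measures lie in this neighborhood.
\end{proposition}

Such a horseshoe is conjugate to a transitive subshift of finite type. It carries an ergodic measure of entropy $b$, and it persists under $C^1$ perturbations.

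\subsection{Approximating a given entropy}

\begin{proposition}\label{approx}
Let $\mu$ be ergodic, $0<b<h:=h_\mu(f)$, and $0<\epsilon<\min\{1,(h-b)/3\}$. Let $u_1,\dots,u_q$ be $1$-Lipschitz functions bounded by $1$. Then there is an ergodic measure $\nu$ of $f$ with
\[
|h_\nu(f)-b|\le3\epsilon,\qquad\Big|\int u_i\,d\nu-\int u_i\,d\mu\Big|\le3\epsilon\quad(1\le i\le q).
\]
Moreover $\htop(g)\ge b-3\epsilon$ for $g$ close to $f$.
\end{proposition}

\begin{proof}
The hypotheses and the conclusions are unchanged if $f$ is replaced by $f^{-1}$. We choose all constants below, and those of Section 4, so that they serve for both maps.

By Proposition \ref{local}(1) there are $\rho\le\rho_0$ with $2A\rho\le\min\{\epsilon,\rho_1\}$, a constant $C_0$, and a set $G^+$ with $\mu(G^+)>7/8$, such that
\begin{equation}\label{e:BK}
\mu(B_l(x,A\rho))\ge C_0^{-1}e^{-l(h+\epsilon)},\qquad
\mu(B_l(x,4A\rho))\le C_0e^{-l(h-\epsilon)}
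\end{equation}
for all $x\in G^+$ and $l\ge0$. Let $G^-$ be such a set for $f^{-1}$.

\medskip
\emph{Step 1: a hyperbolic alternative.}
Let $\mathcal J$ be the set of $(f\times f)$-invariant probability measures on $\{(x,y):d(x,y)\le2\rho\}$ with first marginal $\mu$. Almost every ergodic component of an element of $\mathcal J$ lies in $\mathcal J$.

Suppose that some element of $\mathcal J$ has a second marginal $\nu$ with $\int\varphi\,d\nu\ne0$. We may take it ergodic, and then $\nu$ has no zero exponent. If some balls $B_l(\cdot,\rho)$ cover a set of $\nu$-measure greater than $1/2$, the concentric balls of radius $3\rho$ cover a subset of $G^+$ of $\mu$-measure greater than $3/8$. Each of these larger balls which meets $G^+$ has $\mu$-measure at most $C_0e^{-l(h-\epsilon)}$, by \eqref{e:BK}. So Proposition \ref{local}(2) gives $h_\nu(f)\ge h-\epsilon>b$. Also $|\int u_i\,d\nu-\int u_i\,d\mu|\le2\rho<\epsilon$. In this case both conclusions follow from Proposition \ref{horseshoe}.

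From now on we assume that $\int\varphi\,d\nu=0$ for all these second marginals.

\medskip
\emph{Step 2: the center derivative near typical orbits.}
Cover $M$ by $Q$ sets of diameter at most $2A\rho$, and choose $\eta>0$ with
\begin{equation}\label{e:eta}
\eta\,(2b+3\log Q+6)<\epsilon.
\end{equation}
Put $r:=c\rho/2$, and let $\chi$ and $N_0$ be given by Proposition \ref{gluing}. Define
\[
\psi_L(x):=\max\Big\{\frac1L|S_L\varphi(z)|:\ z\in B_L(x,2\rho)\Big\}.
\]
If $x$ is generic for $\mu$, then $\psi_L(x)\to0$ as $L\to\infty$. Indeed, if $z_L$ attains the maximum, every limit point of the empirical measures of length $L$ of the pairs $(x,z_L)$ lies in $\mathcal J$. So we can fix $L$ with $\int\psi_L\,d\mu<\chi/4$.

Let $\epsilon':=\min\{\epsilon,\chi\}$. By the ergodic theorem we can enlarge $C_0$ and shrink $G^+$, keeping $\mu(G^+)>3/4$, so that
\[
\Big|S_lv(x)-l\int v\,d\mu\Big|\le C_0+\frac{\epsilon'l}{10}
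\]
for $x\in G^+$, $l\ge0$ and $v\in\{u_1,\dots,u_q,\psi_L\}$. We do the same for $f^{-1}$ and $G^-$.

Let $N\ge N_0$ be large, and let $w=f^k(x)$ with $x\in G^+$ and $0\le k\le N$. Subtracting the estimates for $l=k$ and $l=k+N$ gives
\begin{equation}\label{e:typical}
\Big|\frac1NS_Nv(w)-\int v\,d\mu\Big|\le\frac{\epsilon'}2.
\end{equation}
If $d_N(z,w)\le2\rho$, averaging over blocks of length $L$ then yields, for $0\le i<N$,
\begin{equation}\label{e:neutral}
\Big|\sum_{j=i}^{N-1}\varphi(f^jz)\Big|\le S_N\psi_L(w)+2L\|\varphi\|_\infty\le\chi N.
\end{equation}

\medskip
\emph{Step 3: the choice of $\Lambda$ and $V$.}
The set $G:=G^+\cap f^{-2N}(G^-)$ has measure greater than $1/2$. For each $x\in G$ choose a center curve $I_x$ starting at $x$ with
\[
\max_{0\le j\le2N}\len(f^jI_x)=\rho,
\]
and an index $k(x)$ where the maximum is attained. Such a curve exists because the left side varies continuously from $0$ to $\infty$ as the curve is prolonged. For some $k$, the set $G_k:=\{x\in G:k(x)=k\}$ has outer measure at least $1/(4N+2)$. If $k>N$, we replace $f$, $G_k$, $k$ by $f^{-1}$, $f^{2N}(G_k)$, $2N-k$. So we may assume $k\le N$.

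Let $\Lambda_1\subset f^k(G_k)$ be a maximal set whose points are more than $2A\rho$ apart for $d_N$. By the first inequality in \eqref{e:BK}, $G^+$ is covered by at most $C_0e^{k(h+\epsilon)}$ balls $B_k(\cdot,2A\rho)$. Hence $G_k$ is covered by at most $C_0e^{k(h+\epsilon)}\#\Lambda_1$ sets of $d_{k+N}$-diameter at most $4A\rho$. The second inequality in \eqref{e:BK} now gives
\[
\#\Lambda_1\ge\frac{e^{N(h-3\epsilon)}}{C_0^2(4N+2)}.
\]

Each $w=f^k(x)\in\Lambda_1$ is an endpoint of the center curve $J_w:=f^k(I_x)$. This curve has length $\rho$, and its first $N$ iterates have length at most $\rho$. Since $h-3\epsilon>b$ and $r$ is independent of $N$, for large $N$ there is a subset $\Lambda\subset\Lambda_1$ with $\#\Lambda=\lceil e^{bN}\rceil$ such that the midpoints of the $J_w$, $w\in\Lambda$, lie in a single ball $V$ of radius $r$.

Let $x\in V$ and $w\in\Lambda$. By Lemma \ref{transversal} there are $x'\in J_w$ and $z\in B^u(x,\rho)\cap B^s(x',\rho)$. Then $d_N(z,w)\le2\rho$, and \eqref{e:neutral} shows that \eqref{e:word} holds. So Proposition \ref{gluing} applies.

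\medskip
\emph{Step 4: construction of the measure.}
Let $g$ be close to $f$. Let $\Omega$ be the set of pairs $(z,\omega)$, with $z\in M$ and $\omega=(\omega_i)_{i\ge0}$ a sequence in $\Lambda\cup\{*\}$, such that the indices $i$ with $\omega_i\ne*$ are at least $N$ apart and satisfy
\[
d(g^{i+j}z,f^j\omega_i)\le A\rho\qquad(0\le j<N).
\]
This set is compact, and the product of $g$ with the shift maps it into itself. Put $b_N:=\frac1N\log\#\Lambda\ge b$ and $\Theta(p):=-p\log p-(1-p)\log(1-p)$. We assume that $N\ge2$ is so large that
\[
\Theta(1/N)\le\eta b,\qquad(1+\eta)b_N\le(1+2\eta)b.
\]

For each $k$, Proposition \ref{gluing} gives $(\#\Lambda)^k$ points of $\Omega$ whose sequences $\omega$ have distinct initial words of length $l_k:=\lceil(1+\eta)kN\rceil$. Take the uniform measure on these points, average its first $l_k$ images, and pass to a limit along a subsequence. Cylinders are open and closed. So the usual proof of the variational principle shows that the $\omega$-marginal of the limit has entropy at least $b_N/(1+\eta)$. Passing to an ergodic component, we obtain an ergodic measure $\pi$ on $\Omega$ whose $\omega$-marginal has entropy $h'\ge(1-\eta)b_N$.

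Let $\nu$ be the first marginal of $\pi$. It is ergodic for $g$. Let $p:=\pi\{\omega_0\ne*\}\le1/N$. The entropy of the single symbol $\omega_0$ bounds $h'$, so
\[
(1-\eta)b_N\le h'\le\Theta(p)+pNb_N.
\]
Therefore
\begin{equation}\label{e:frequency}
pN\ge1-2\eta,\qquad h'\le(1+2\eta)b.
\end{equation}
The points of $\Lambda$ are more than $2A\rho$ apart for $d_N$. So $\omega$ is determined by $z$ and the set $\{i:\omega_i\ne*\}$, which gives $h'\le h_\nu(g)+\Theta(p)$. Hence
\begin{equation}\label{e:lower}
\htop(g)\ge h_\nu(g)\ge(1-2\eta)b\ge b-\epsilon.
\end{equation}

\medskip
\emph{Step 5: the remaining estimates for $g=f$.}
Call $[i,i+N)$ a \emph{window} if $\omega_i\ne*$. For $\pi$-almost every point the windows have density $pN\ge1-2\eta$. By \eqref{e:typical}, the average of $u_i$ along the orbit over a window is within $A\rho+\epsilon/2$ of $\int u_i\,d\mu$. Thus
\[
\Big|\int u_i\,d\nu-\int u_i\,d\mu\Big|\le A\rho+\frac\epsilon2+4\eta\le3\epsilon.
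\]

By the Shannon--McMillan--Breiman theorem and the ergodic theorem, for all large $l$ there is a set of $\pi$-measure greater than $1/2$ on which the word $\omega_0\cdots\omega_{l-1}$ takes at most $e^{l(h'+\epsilon)}$ values, and at most $3\eta l$ times in $[0,l)$ lie outside the windows. For each of these words, the corresponding points $z$ are covered by at most $Q^{3\eta l}$ sets of $d_l$-diameter at most $2A\rho\le\rho_1$. Propositions \ref{expansive} and \ref{local}(2), with \eqref{e:eta} and \eqref{e:frequency}, give
\[
h_\nu(f)\le h'+\epsilon+3\eta\log Q\le b+2\epsilon.
\]
Together with \eqref{e:lower}, this finishes the proof.
\end{proof}

\subsection{Exact values and continuity}

\begin{proof}[Proof of Main Theorem \ref{main1}]
Fix $\beta\ge0$, and let $\mathcal X$ be the weak$^*$ closure of the set of ergodic measures with entropy greater than $\beta$. By upper semicontinuity, $h_\nu(f)\ge\beta$ on $\mathcal X$, and the sets
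\[
\mathcal X_k:=\{\nu\in\mathcal X:h_\nu(f)<\beta+1/k\}
\]
are open in $\mathcal X$. They are dense in $\mathcal X$ by Proposition \ref{approx}, applied with $\beta<b<\min\{h_\mu(f),\beta+1/k\}$ and $\epsilon$ small. The ergodic measures form a dense $G_\delta$ subset of $\mathcal X$. By Baire's theorem, the ergodic measures of entropy exactly $\beta$ are dense in $\mathcal X$. If $\beta<\htop(f)$, then $\mathcal X\ne\emptyset$ by the variational principle. This proves (1).

The last assertion of Proposition \ref{approx} and the variational principle show that $\htop$ is lower semicontinuous at $f$. With Proposition \ref{expansive}, this proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
In case (1), accessibility holds on a $C^1$ open and $C^r$ dense set by \cite{RRU}. In case (2) it always holds, by the work of Fenley and Potrie \cite{FP1}, \cite{FP2}; see also the account in \cite{Fe}.
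\end{proof}

\section{A partially hyperbolic counterexample}
We shall run a geodesic flow at high speed near one value of a center coordinate. An orbit can stay at this value forever only over a uniquely ergodic set $Y$. Since volume is preserved, nearby orbits must come back, and we arrange that coming back takes much longer than passing through.

\subsection{A family of vector fields}
Let $Z:=(\mathbb R/10\mathbb Z)\times S^2$. Denote by $t$ the circle coordinate, and by $\varrho:S^2\to[0,1]$ the affinely normalized height function. The area form of $S^2$ is a constant multiple of $d\varrho\wedge d\vartheta$, where $\vartheta$ is the longitude. Choose smooth functions $a_0,a_1,b:\mathbb R/10\mathbb Z\to[0,1/4]$ such that:
\begin{enumerate}
\item $a_0(t)=t^2/8$ and $a_1=b=1/4$ on $[-1,1]$;
\item $a_0>0$ on $[-3,3]\setminus\{0\}$, and $a_1=0$ outside $[-2,2]$;
\item $a_0=b=0$ on $[4,6]$.
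\end{enumerate}
For a parameter $p\in[0,1]$ put $a:=a_0+pa_1$ and
\[
H_p(t,\varrho):=a\varrho+b\varrho^2+(1-a-b)\varrho^4.
\]
Let $\xi_p$ be the vector field on $Z$ given by $\dot\vartheta=0$ and
\begin{equation}\label{e:ode}
\begin{aligned}
\dot t&=\partial_\varrho H_p=a+2b\varrho+4(1-a-b)\varrho^3,\\
\dot\varrho&=-\partial_tH_p=-a'(\varrho-\varrho^4)-b'(\varrho^2-\varrho^4).
\end{aligned}
\end{equation}
The field $\varrho(1-\varrho)\partial_\varrho$ is a constant multiple of the gradient of $\varrho$. So $\xi_p$ is smooth at the poles, and $\{\varrho=0\}$ is invariant. The Hamiltonian form of \eqref{e:ode} shows that $\xi_p$ preserves the product volume. Note also that $H_p\le\varrho$ and $0\le H_p\le\dot t\le4$.

\begin{lemma}\label{slow}
There is $C_1$ with the following property. Consider a solution of \eqref{e:ode} with $\varrho>0$, where $p\in[0,1]$ is any piecewise constant function of time. Then $t$ makes infinitely many turns around the circle. For $0<r\le1$, the proportion of time spent in $\{|t|\le r\}$ during each turn from $t=-1$ to $t=9$ is at most $C_1\sqrt r$.
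\end{lemma}

\begin{proof}
On $[-1,1]$ we have
\[
\dot t\ge\frac{t^2}8+\frac\varrho2,\qquad\dot\varrho=-\frac t4(\varrho-\varrho^4).
\]
So $\varrho$ does not decrease while $-1\le t\le0$, and the solution reaches $t=0$ with some value $\varrho_0>0$. Moreover $|d\varrho/dt|\le|t|/2$. Hence $\varrho_0-t^2/4\le\varrho\le\varrho_0$ throughout the passage, and
\[
\dot t\ge\max\{\varrho_0/2,\ t^2/8\}.
\]
The time spent in $\{|t|\le r\}$ is therefore at most
\begin{equation}\label{e:fast}
C\min\{r\varrho_0^{-1},\varrho_0^{-1/2}\}\le C\sqrt r\,\varrho_0^{-3/4}.
\end{equation}
Here and below $C$ depends only on $a_0,a_1,b$.

On $[-2,-1]$ and $[1,2]$ the speed $\dot t$ is bounded below, and $|\dot\varrho|\le C\varrho$. So the solution reaches $t=2$ with $0<H_p\le\varrho\le C\varrho_0$. On $[2,8]$ the function $H_p$ does not depend on $p$. It thus has a constant value $H$ along the solution, and this interval is crossed because $\dot t\ge H$. On $[4,6]$ we have $\dot t=4\varrho^3=4H^{3/4}$. So crossing $[4,6]$ takes time at least $C^{-1}\varrho_0^{-3/4}$. Comparing with \eqref{e:fast} proves the lemma.
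\end{proof}

\subsection{The diffeomorphism}
Let $\Phi_s$ be the geodesic flow on the unit tangent bundle $X$ of a closed surface of curvature $-1$. It preserves volume, and in a suitable metric $T\Phi_s$ multiplies the stable, flow and unstable directions by $e^{-s}$, $1$ and $e^s$.

The flow has a transverse homoclinic orbit, so it contains a suspension of the full shift on two symbols. This shift contains a uniquely ergodic subshift of positive entropy \cite{Gr}. Its suspension is a compact invariant set $Y\subset X$ on which the flow is uniquely ergodic, with entropy $h_0\in(0,1]$. For $T>0$,
\begin{equation}\label{e:Y}
h_\nu(\Phi_T)=Th_0\quad\text{for every $\Phi_T$-invariant probability $\nu$ on }Y.
\end{equation}
Indeed, the measures $(\Phi_s)_*\nu$ all have the same entropy for $\Phi_T$, and their average over $0\le s\le T$ is the unique flow invariant measure. Choose a smooth function $\psi:X\to[0,1]$ whose zero set is $Y$.

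\begin{proof}[Proof of Main Theorem \ref{main2}]
Put $T:=h_*/h_0>1$, and choose $0<r<1/2$ with $TC_1\sqrt{2r}\le1/2$. Let $v:Z\to[1,T]$ be a smooth function of $t$ alone, equal to $T$ at $t=0$ and to $1$ outside $\{|t|\le r\}$. For $\epsilon\ge0$ let $\Xi^\epsilon_p$ be the time $\epsilon$ map of $\xi_p$. Define a map of $M:=X\times Z$ by
\[
f_\epsilon(x,z):=\big(\Phi_{v(z')}(x),\,z'\big),\qquad z':=\Xi^\epsilon_{\psi(x)}(z).
\]
It is the composition of two smooth skew products, each of which preserves the product volume. It leaves invariant the $4$-manifold $M_0:=\{\varrho=0\}$.

The map $f_0$ multiplies the stable and unstable directions of $\Phi$ by $e^{-v}$ and $e^v$. It preserves the sum $E^c$ of the flow direction and $TZ$, on which it acts by the shear $(\alpha,\zeta)\mapsto(\alpha+dv(\zeta),\zeta)$. If we multiply the metric of $Z$ by a large constant, this shear and its inverse have norm less than $e^{1/20}$. So $f_0$ and $f_0|_{M_0}$ are partially hyperbolic, with center dimensions $4$ and $2$.

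Fix $0<\epsilon<r/4$ so small that the same is true of $f:=f_\epsilon$, with
\[
\log\|Tf|_{E^u}\|\le v+1/4,\qquad\log\|Tf|_{E^c}\|\le1/16.
\]
Ruelle's inequality \cite{Ru} then gives, for every ergodic measure $\nu$,
\begin{equation}\label{e:ruelle}
h_\nu(f)\le\int v\,d\nu+\frac12\le\frac32+T\,\nu\{|t|\le r\}.
\end{equation}

The $Z$-coordinates of an orbit of $f$ are the values at times $0,\epsilon,2\epsilon,\dots$ of a solution of \eqref{e:ode} with piecewise constant $p$. There are two cases.

Suppose first that $\nu(M_0)=0$. If the solution is in $\{|t|\le r\}$ at time $j\epsilon$, it stays in $\{|t|\le2r\}$ until time $(j+1)\epsilon$. Apply the ergodic theorem along the times at which the turns are completed. By Lemma \ref{slow} we get $\nu\{|t|\le r\}\le C_1\sqrt{2r}$. So $h_\nu(f)\le2$ by \eqref{e:ruelle}.

Suppose next that $\nu(M_0)=1$. On $M_0$ we have $\dot t=a\ge0$, and $a=0$ on $[4,6]$. So $t$ moves monotonically and cannot complete a turn. By Poincar\'e recurrence, $t$ is constant along $\nu$-almost every orbit, which forces
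\[
a_0(t)+\psi(x)a_1(t)=0\qquad\nu\text{-almost everywhere}.
\]
By ergodicity $t$ has a single value. If it lies outside $[-3,3]$, then $h_\nu(f)\le2$ by \eqref{e:ruelle}. Otherwise $t=0$ and $\psi(x)=0$, so $\nu$ is carried by $Y\times\{z_0\}$, where $z_0\in Z$ is the point $t=0$, $\varrho=0$. This set is invariant and $f$ acts on it as $\Phi_T$. By \eqref{e:Y}, all its invariant measures have entropy $Th_0=h_*$.

This proves \eqref{e:gap}. Since $Y\times\{z_0\}\subset M_0$, the variational principle gives $\htop(f)=\htop(f|_{M_0})=h_*$.
\end{proof}

\begin{remark}
If $\psi$ is replaced by $(\psi+\delta)/(1+\delta)$ with $\delta>0$ small, the same proof gives topological entropy at most $2$. So $\htop$ is discontinuous at $f$, even under volume preserving $C^\infty$ perturbations.
\end{remark}

\end{document}
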